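# Tensor tomography on simple manifolds and non-trapping surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the geodesic ray transform is solenoidally injective on symmetric tensors of every order, on every smooth simple manifold of any dimension. The same holds on every non-trapping surface with strictly convex boundary. Both results allow an arbitrary smooth complex matrix connection and Higgs field as attenuation. They follow from a local theorem for smooth metrics that uses only the geodesics close to a single tangent direction. As consequences, the non-abelian X-ray transform is injective modulo gauge on all simple manifolds, and every smooth simple metric is locally boundary rigid.

## 1. Introduction

Let $(M,g)$ be a compact connected Riemannian manifold with boundary, of dimension $n\ge2$. All data are $C^\infty$ unless stated otherwise. We call $M$ *simple* if it is non-trapping, has strictly convex boundary and has no conjugate points. Let $X$ be the geodesic vector field.

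An *attenuation* is a function $\mathcal A(x,v)=A_x(v)+\Phi(x)$ on the unit sphere bundle $SM$, where $A$ is a one-form and $\Phi$ a function, both with values in $\mathbb C^{N\times N}$. For $f:SM\to\mathbb C^N$ and a unit speed geodesic $\gamma:[0,\tau]\to M$ with endpoints on $\partial M$, put
$$
I_{\mathcal A}f(\gamma)=\int_0^\tau E(t)f(\gamma,\dot\gamma)\,dt,\qquad \dot E=E\,\mathcal A(\gamma,\dot\gamma),\quad E(0)=\mathrm{Id}.
$$
We say that $f$ has *degree at most $m$* if it is a polynomial in $v$ of degree at most $m$. The transform annihilates $(X+\mathcal A)p$ whenever $p$ vanishes over $\partial M$. The tensor tomography problem asks whether its kernel in degree at most $m$ consists only of such functions with $p$ of degree at most $m-1$. This property is called *s-injectivity*.

### Previous results

*Simple manifolds.* For $\mathcal A=0$, the cases $m=0,1$ are due to Mukhometov [Mu] and Anikonov–Romanov [AR]. In dimension $n\ge3$, all other results need further hypotheses. Some restrict the curvature, as in Pestov–Sharafutdinov [PeS] and Paternain–Salo [PS2]. Others treat real analytic or generic data: Stefanov–Uhlmann [SU] for 2-tensors, Zhou [Z] for connections, and Assylbekov [A] for attenuated 2-tensors.

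*Simple surfaces.* Salo–Uhlmann [SaU] treated scalar attenuations, and Paternain–Salo–Uhlmann [PSU2] treated tensors of all orders. See [PSU1, KMM, PS1] for further attenuated cases.

*Convex functions.* For $n\ge3$, Uhlmann–Vasy [UV] proved local injectivity near a strictly convex boundary point, and global injectivity under a convex foliation condition. This was extended to tensors in [SUV, HUZ], and to matrix attenuations with $m\le1$ in [PSUZ]. The method does not work for $n=2$. Nor does it reach all simple manifolds, since Lam [L] and Amar [Am], among others, have constructed simple manifolds without convex foliations.

*Limited angle data.* Support theorems are known in the real analytic category [BQ, KS]. They fail for general smooth weights, by Boman's example [B].

Thus s-injectivity remained open on simple manifolds of dimension $n\ge3$, even for unattenuated 2-tensors and for functions with a scalar attenuation. On smooth non-trapping surfaces it was open even for unattenuated functions. See the problem lists in [PSU3, R].

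### New results

**Theorem 1.** *Let $\partial M$ be strictly convex, and assume one of the following:*

*(a) $M$ is simple;*

*(b) $M$ admits a smooth strictly convex function;*

*(c) $n=2$ and $M$ is non-trapping.*

*Let $\mathcal A$ be any attenuation, and let $f$ have degree at most $m$. If $I_{\mathcal A}f=0$, then $f=(X+\mathcal A)p$ for a smooth $p$ of degree at most $m-1$ that vanishes over $\partial M$. For $m=0$ this means $f=0$.*

**Theorem 2.** *Let $n\ge2$, and let $v_0$ be a unit vector tangent to $\partial M$ at $x_0$. Assume that $\partial M$ is strictly convex in the direction $v_0$. Let $f$ have degree at most $m$. Suppose that $I_{\mathcal A}f(\gamma)=0$ whenever the lift of $\gamma$ lies in a fixed neighbourhood of the two points $(x_0,\pm v_0)$. Then $f=(X+\mathcal A)p$ over a neighbourhood of $x_0$, where $p$ is smooth, has degree at most $m-1$ and vanishes over $\partial M$.*

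**Corollary 3.**

*(i) Under (a), (b) or (c), suppose that $(A,\Phi)$ and $(A',\Phi')$ have the same parallel transport along all geodesics joining boundary points. Then $A'=G^{-1}dG+G^{-1}AG$ and $\Phi'=G^{-1}\Phi G$ for a smooth $G:M\to GL(N,\mathbb C)$ with $G|_{\partial M}=\mathrm{Id}$.*

*(ii) The stability estimate of [A, Theorem 1.2] holds for every smooth simple metric and every smooth complex scalar attenuation.*

*(iii) There is an integer $k$ such that every smooth simple metric on $M$ has a $C^k$ neighbourhood in which any two metrics with the same boundary distance function are isometric by a diffeomorphism fixing $\partial M$.*

Part (iii) is the local form of Michel's boundary rigidity conjecture. We do not prove the global conjecture.

### Method

The transport equation is only smooth in $x$, but it is polynomial in $v$. We use this in place of analyticity of the metric.

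1. A weighted energy estimate shows that the solution is analytic in $v$ near the tangent direction.
2. We restrict $v$ to two-planes and continue the solution to complex angles, using a Hartogs-type lemma.
3. The continuations from the two half-planes match on the real circle. This forces the solution to be a polynomial.

Step 1 combines the Pestov identity with a Carleman multiplier. Complex velocities were used in two dimensions in [ABK, N, BP]. Step 2 is modelled on the Hartogs–Lewy extension theorem, and uses the commutator estimate of Kohn and Hörmander together with an FBI-type Gaussian cutoff. The passage from local to global follows the deformation idea of the analytic support theorems [BQ, KS].

## 2. Homogeneous systems

Fix integers $d=(d_1,\dots,d_r)$. A *section of degree $d$* is a $\mathbb C^r$-valued function on a conic open subset of $TM\setminus0$ such that
$$u^i(x,\lambda v)=\lambda^{d_i}u^i(x,v)\qquad(\lambda\in\mathbb R\setminus0).$$
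It is *polynomial* if its components are polynomials in $v$ with smooth coefficients. Its components of negative degree then vanish.

We consider operators $P=X+B(x,v)$, where $B_{ij}$ is a homogeneous polynomial in $v$ of degree $1+d_i-d_j$. Such an operator maps sections of degree $d$ to sections of degree $d+1=(d_i+1)_i$.

The equation $(X+\mathcal A)u=f$ on $SM$ can be put in this form. Using $|v|^2=1$, write $f=f^1+f^2$ with $f^1,f^2$ homogeneous polynomials of degrees $m,m-1$. Split $u=u^1+u^2$ into parts having the parities of $m-1$ and $m-2$ in $v$. Extend these parts homogeneously with $d=(m-1,m-2)$. The equation becomes
$$
(X+A)u^1+|v|^2\Phi u^2=f^1,\qquad (X+A)u^2+\Phi u^1=f^2. \tag{1}
$$

All our results come from the following continuation theorem.

**Theorem 4.** *Let $z(t)=(\gamma(t),\dot\gamma(t))$ be a lifted geodesic, with $z(0)=(x_0,v_0)$ and $x_0$ an interior point. Let $\rho$ be a smooth real function with*
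$$\rho(x_0)=0,\quad d\rho(x_0)\ne0,\quad(\rho\circ\gamma)'(0)=0,\quad(\rho\circ\gamma)''(0)>0.$$
*Let $u$ be a smooth section of degree $d$ near $z(0)$. Suppose that $f=Pu$ is polynomial and vanishes over $\{\rho>0\}$. Suppose also that $u$ vanishes near $z(t)$ for every small $t\neq0$. Then, near $z(0)$, the section $u$ is polynomial and vanishes over $\{\rho>0\}$.*

The last assertion is immediate. Fix a small $t_1>0$. For $(x,v)$ near $z(0)$, the function $\rho$ is convex along the orbit of $(x,v)$ on $[-t_1,t_1]$, and $u$ vanishes at both ends. If $\rho(x)>0$, then $\rho>0$ on one half of this orbit. ODE uniqueness gives $u(x,v)=0$.

Sections 3 and 4 prove that $u$ is polynomial.

## 3. Analyticity in the velocity

**Proposition 5.** *In local coordinates, $u$ extends to a smooth function of $(x,v)$, holomorphic in $v$, for $x$ near $x_0$ and $v$ in a complex ball about $v_0$.*

*Proof.* Take a relatively compact flow box about $z(0)$ in $TM$. Let $t$ be its time coordinate, so that $Xt=1$ and $t(z(0))=0$. We work on the space of triples $(x,v,w)$, with $(x,v)$ in the box and $w\in S_xM$, equipped with its natural measure.

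Let $X$ and $Y$ be the vector fields that move $x$ with velocities $v$ and $w$ respectively, while parallel transporting both vectors. Let $V=w\cdot\partial_v$. These three fields are divergence free, and
$$[V,X]=Y,\qquad [V,Y]=0.$$
The curvature field $\mathcal R=[X,Y]$ differentiates only in $(v,w)$ and has bounded coefficients.

Put $u_k=V^ku$. For large $k$ we have $V^kf=0$, so
$$
Xu_k+kYu_{k-1}=g_k:=-V^k(Bu). \tag{2}
$$
The function $u_k$ is a homogeneous polynomial of degree $k$ in $w$, and $\partial_wu_k=k\,\partial_vu_{k-1}$. Expansion in spherical harmonics gives $\|\partial_wu_k\|_{L^2(S_xM)}\le Ck\|u_k\|_{L^2(S_xM)}$. Hence, at each $(x,v)$,
$$
\|\mathcal Ru_{k-1}\|_{L^2(S_xM)}\le C_0\big(\|u_k\|_{L^2(S_xM)}+k\|u_{k-1}\|_{L^2(S_xM)}\big). \tag{3}
$$

*The weight.* Set $K=C_0+8$ and restrict the box to $|t|\le t_1$, where $t_1\le1/K$ is small. Choose a smooth $\chi(x,v)\ge0$ with $X\chi=0$ and $\chi(z(0))>0$. We take its support in so thin a tube that $u=0$ near both ends of the tube. Define $\psi=\chi e^{Kt^2/2}$ and, with $L^2$ norms,
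$$
a_k=\|\psi^ku_k\|,\qquad b_k=\|\psi^kYu_{k-1}\|,\qquad e_k=\sum_{l=1}^{1+\deg B}k^l(a_{k-l}+b_{k-l}).
$$
Here $\deg B\ge0$ is a bound for the degrees of the entries of $B$. We claim that for large $k$,
$$a_k+b_k\le Ce_k, \tag{4}$$
with $C$ independent of $k$.

Put
$$
h=\psi^ku_{k-1},\qquad \alpha=\frac{X\psi}{\psi}=Kt,\qquad \beta=\frac{V\psi}\psi,\qquad \omega=\alpha\beta-\frac{Y\psi}\psi,
$$
and let $Q=Y-\alpha V-\beta X$. Equation (2) becomes
$$
XVh+kQh+k^2\omega h=\psi^kg_k+k(X\beta)h. \tag{5}
$$
We have $|\alpha|\le1$. Since $X\psi=\alpha\psi$, the functions $\beta,\omega,X\beta,X\omega$ are $O(\psi^{-1})$. The functions $V\beta,V\omega,Y\omega$, and therefore $\operatorname{div}(\omega Q)$, are $O(\psi^{-2})$. For large $k$, the powers of $\psi$ in $h$ cancel all denominators, so the integrations by parts below are valid.

From Leibniz's rule, from (2) with $k-1$ in place of $k$, and from (3), we obtain
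$$
\begin{gathered}
\|\psi^kg_k\|\le C(a_k+e_k),\qquad k\|h/\psi\|+\|Xh/\psi\|\le Ce_k,\\
\|Vh-\psi^ku_k\|+\|Yh-\psi^kYu_{k-1}\|\le Ce_k,\\
\|\mathcal Rh\|\le C_0\|Vh\|+Ce_k .
\end{gathered} \tag{6}
$$

*The energy estimate.* Integration by parts and the commutator relations give
$$
\begin{aligned}
2\operatorname{Re}\langle XVh,Yh\rangle&=-\|Yh\|^2-\operatorname{Re}\langle Vh,\mathcal Rh\rangle,\\
-2\operatorname{Re}\langle XVh,\alpha Vh\rangle&=K\|Vh\|^2,\\
-2\operatorname{Re}\langle XVh,\beta Xh\rangle&=\int (V\beta)|Xh|^2+2\operatorname{Re}\langle Yh,\beta Xh\rangle,\\
2\operatorname{Re}\langle\omega h,Qh\rangle&=-\int\operatorname{div}(\omega Q)|h|^2 .
\end{aligned}
$$
Pair (5) with $2Qh$ and take real parts. These identities and (6) yield
$$
k\|Qh\|^2+K\|Vh\|^2\le2\|Yh\|^2+\|Vh\|\,\|\mathcal Rh\|+Ck^{-1}a_k^2+Ce_k^2 .
$$
Since $Y=Q+\alpha V+\beta X$, we also have
$$\|Yh\|^2\le3\|Qh\|^2+3\|Vh\|^2+Ce_k^2.$$
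For large $k$, the right side of the energy estimate is therefore at most
$$6\|Qh\|^2+(C_0+7)\|Vh\|^2+Ce_k^2.$$
By the choice of $K$, we get $\|Qh\|+\|Vh\|+\|Yh\|\le Ce_k$. This proves (4).

Induction now gives $a_k\le C^{k+1}k!$. The coefficients of a homogeneous polynomial of degree $k$ are bounded by $C^{k+1}$ times its $L^2$ norm on the sphere. Hence
$$\|\partial_v^\nu u\|_{L^2}\le C^{|\nu|+1}|\nu|!$$
on a fixed neighbourhood of $z(0)$. By Sobolev's inequality in $v$, the map $v\mapsto u(\cdot,v)$ extends holomorphically to a complex ball $D$ about $v_0$, with values in $L^2$ of a neighbourhood of $x_0$.

*Smoothness in $x$.* For $v\in D$ we have, in distributions,
$$v\cdot\partial_xu=f-Bu+\Gamma(v,v)\cdot\partial_vu, \tag{7}$$
where $\Gamma$ denotes the Christoffel symbols. For balls $D'\Subset D''\Subset D$, for $\xi\in\mathbb R^n$ and for holomorphic $F$,
$$|\xi|\,\|F\|_{L^2(D')}\le C\|(v\cdot\xi)F\|_{L^2(D'')}.$$
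To see this, fix a small $\epsilon$ and consider the complex line in direction $\xi$ through a point of $D'$. On one of the circles of radii $\epsilon$ and $3\epsilon$ about that point, $|v\cdot\xi|\ge\epsilon|\xi|$. The maximum principle and the mean value inequality give the estimate.

Now cut off (7) in $x$, take the Fourier transform in $x$, and apply this estimate. It shows that if $u$ is holomorphic on $D$ with values in $H^s_{\rm loc}$, then it is holomorphic with values in $H^{s+1}_{\rm loc}$. Iteration finishes the proof. ∎

## 4. Continuation in the complex angle

### 4.1. The equations on two-planes

Choose coordinates with $x_0=0$ and $v_0=\partial_1$, in which $y:=x^2$ is a positive multiple of $\rho$. By Proposition 5 and homogeneity, $u$ is holomorphic in a complex cone $|(v^2,\dots,v^n)|<\delta|v^1|$. After multiplying $x^2,\dots,x^n$ by a large constant, we may take $\delta=4$. The extension satisfies $Pu=f$ and vanishes for $y\ge0$.

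Let $\mathcal N$ be a small neighbourhood of $0$ in the space of points $b=(x,\xi,\zeta)$, where $\xi,\zeta\in\mathbb R^{n-2}$ have indices $3,\dots,n$. Put
$$e_1=(1,0,\xi),\qquad e_2=(0,1,\zeta),\qquad v(b,s)=e_1\cos s+e_2\sin s,$$
and write $u(b,s)=u(x,v(b,s))$. This function is smooth, and holomorphic in $s$, wherever $|\tan s|<3$. That set contains
$$
\{\operatorname{Im}s\ge\tfrac12\}\ \cup\ \{|\sin\operatorname{Re}s|\le1/\sqrt2\}. \tag{8}
$$

Define vector fields $H_1,H_2$ on $\mathcal N$ by
$$
H_ix=e_i,\qquad H_ie_j=-\Gamma(e_i,e_j)+\Gamma^1(e_i,e_j)e_1+\Gamma^2(e_i,e_j)e_2 .
$$
The first two components of the last expression vanish, so it does define $H_i\xi$ and $H_i\zeta$. These fields parallel transport the plane spanned by $e_1,e_2$. Symmetry of $\Gamma$ gives $[H_1,H_2]x=0$, so
$$[H_1,H_2]\in\operatorname{span}(\partial_\xi,\partial_\zeta). \tag{9}$$
Let $\mathcal D$ be the distribution with frame $H_1,H_2,\partial_\xi,\partial_\zeta$. For $a\in\{0,3,\dots,n\}$ define
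$$
X_0=\cos s\,H_1+\sin s\,H_2+F\partial_s,\qquad X_a=\cos s\,\partial_{\zeta_a}-\sin s\,\partial_{\xi_a}\quad(a\ge3),
$$
where $F=\Gamma^1(v,v)\sin s-\Gamma^2(v,v)\cos s$. Then $X_0x=v$ and
$$X_0v=-\Gamma(v,v)+\big(\Gamma^1(v,v)\cos s+\Gamma^2(v,v)\sin s\big)v.$$
For $a\ge3$ we have $X_ax=X_av=0$. Euler's identity therefore gives
$$
(X_0+B_0)u=f,\qquad X_au=0\quad(a\ge3), \tag{10}
$$
for a matrix $B_0$. The functions $F$, $B_0$ and $f$ are trigonometric polynomials in $s$, smooth in $b$. The function $F$ is real for real $s$.

The vector $e^{is}v(b,s)$ is an affine function of $e^{2is}$, and lies in our complex cone also at $e^{2is}=0$. By homogeneity, for $\operatorname{Im}s\ge\frac12$,
$$
u(b,s)=\sum_jc_j(b)e^{ijs},\qquad c^l_j=0\ \text{ unless }\ j\in-d_l+2\mathbb N_0 . \tag{11}
$$
Moreover $\|c_j\|_{C^\nu}\le C_\nu e^{j/2}$ for every $\nu$.

Let $\Psi(b)$ be the infimum of those $\sigma>0$ for which $\|c_j\|_{L^2}=O(e^{j\sigma})$ on some neighbourhood of $b$. Then $\Psi$ is upper semicontinuous, $0\le\Psi\le\frac12$, and $\Psi=0$ for $y>0$. By interpolation with the $C^\nu$ bounds, if $\sigma>\Psi(b)$ then every derivative of $c_j$ is $O(e^{j\sigma})$ near $b$.

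Thus (11) defines a smooth solution of (10) on $\{\operatorname{Im}s>\Psi(b)\}$. By the identity theorem in $s$, it agrees with the original function where this set meets (8).

### 4.2. A Hartogs-type lemma

Let $\sigma(b)>0$ be smooth. Parametrize its graph by $s=\theta+i\sigma(b)$, with $\theta\in\mathbb R/2\pi\mathbb Z$, and put $T=\partial_\theta$. On restrictions of functions holomorphic in $s$, the field $X_a$ acts as
$$L_a=X_a-i(X_a\sigma)T.$$
In this formula $\partial_s$ is replaced by $T$, and the coefficients are evaluated at $s=\theta+i\sigma(b)$.

Since $\sigma>0$, the fields $T,L_a,\bar L_a$ form a frame of the complexification of $\mathcal D\oplus\mathbb RT$. By (9), each $[L_a,\bar L_a]$ is a section of this bundle. In particular,
$$
[L_0,\bar L_0]=-i\sinh(2\sigma)\,\ell\,T+\sum_a(\mu_aL_a-\bar\mu_a\bar L_a). \tag{12}
$$
Here $\ell$ is a real function that depends only on the 2-jet of $\sigma$. It plays the role of the Levi form.

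**Lemma 6.** *Suppose that $\Psi\le\sigma$ near $b_1$, and that $\ell(b_1,\theta)>0$ whenever $|\sin\theta|\ge\frac12$. Then $\Psi(b_1)<\sigma(b_1)$.*

*Proof.* Suppose that equality holds at $b_1$. Adding $|b-b_1|^4$ to $\sigma$, we may assume that it holds only there. Work on a small closed ball about $b_1$ on which $\ell$ is bounded below by a positive constant for $|\sin\theta|\ge\frac12$. This bound persists when a small constant is added to $\sigma$.

Take a cutoff $\chi(b)$ supported in the ball and equal to $1$ near $b_1$. Set
$$w_j=\chi e^{-j\sigma}c_je^{ij\theta}.$$
Then $\|w_j\|_{C^1}\le e^{o(j)}$. Since $\Psi(b_1)=\sigma(b_1)$, there is a sequence $k\to\infty$ along which $\|w_k\|\ge e^{-o(k)}$. Unmarked norms are those of $L^2(db\,d\theta)$.

Write $L_a=\sum_le^{il\theta}L_{a,l}$, a finite sum in which the fields $L_{a,l}$ are independent of $\theta$. Expand the zero-order terms of (10) in the same way. Taking Fourier coefficients in (10) gives
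$$
\sum_le^{il\theta}(L_{a,l}+B_{a,l})w_{j-l}=O(e^{-cj}). \tag{13}
$$
Indeed, $f$ has finitely many modes, and $\Psi<\sigma$ on $\operatorname{supp}d\chi$. Note also that adding a constant $\delta$ to $\sigma$ multiplies $L_{a,l}$ by $e^{-l\delta}$.

*Step 1: choice of a frequency window.* Fix $0<\epsilon<1$ and let $k\to\infty$ along our sequence. Below, $C$ and $c$ do not depend on $\epsilon$ or $k$. "Exponentially small" means $O(e^{-c_\epsilon k})$ for some $c_\epsilon>0$.

Let $\nabla_{\mathcal D}$ denote the derivatives along the frame of $\mathcal D$. For $\eta\in\mathbb R$ put
$$
N_j^2=\|w_j\|^2+k^{-2}\|\nabla_{\mathcal D}w_j\|^2,\qquad m_j=e^{-\epsilon(j-\eta)^2/(2k)},\qquad Z(\eta)=\sum_{j=0}^{2k}m_j^2N_j^2 .
$$
Choose $\eta$ to maximize $\log Z(\eta)-\epsilon(\eta-k)^2/k$. We have $Z\le e^{o(k)}$ everywhere and $Z(k)\ge e^{-o(k)}$. Hence $\eta=k+o(k)$, and $Z:=Z(\eta)\ge e^{-o(k)}$.

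Let $\bar j$ be the mean of $j$ for the probability weights $m_j^2N_j^2/Z$. Then
$$(\log Z)'=\frac{2\epsilon}k(\bar j-\eta),\qquad(\log Z)''=\frac{4\epsilon^2}{k^2}\operatorname{Var}(j)-\frac{2\epsilon}k.$$
The first and second derivative conditions at the maximum give
$$
\bar j-\eta=\eta-k=o(k),\qquad\sum_{j=0}^{2k}(j-\bar j)^2m_j^2N_j^2\le\frac k\epsilon Z . \tag{14}
$$

Set
$$U=\sum_{j=0}^{2k}m_jw_j,\qquad \delta=\epsilon(\bar j-\eta)/k=o(1).$$
The omitted terms of the full series $\sum_j m_jw_j$ have an exponentially small sum in $C^1$. For bounded $l$ and $0\le j\le2k$,
$$|m_{j+l}-e^{-l\delta}m_j|\le C\epsilon\,\frac{|j-\bar j|+1}{k}\,m_j .$$
Let $L_a^\delta$ and $\ell^\delta$ be the objects associated with $\sigma+\delta$. Multiply (13) by $m_j$ and sum over $j$. Orthogonality of Fourier modes, the bound $\|L_{a,l}w_j\|\le CkN_j$, and (14) give
$$\|L^\delta_aU\|^2\le C(\epsilon k+1)Z \tag{15}$$
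for large $k$.

*Step 2: $U$ is exponentially small where $|\sin\theta|\le\frac12$.* For any $h>0$,
$$
\sum_jm_jw_j=\chi(b)\sqrt{\frac k{2\pi\epsilon}}\int_{\mathbb R+ih}e^{-i\eta\tau-k\tau^2/(2\epsilon)}\,u\big(b,\theta+i\sigma(b)+\tau\big)\,d\tau .
$$
By (8), we may lower the part $|\operatorname{Re}\tau|\le\pi/12$ of the contour to $\operatorname{Im}\tau=-h$, adding two vertical segments. The exponential has modulus
$$\exp\big(\eta\operatorname{Im}\tau-k\operatorname{Re}(\tau^2)/(2\epsilon)\big).$$
For fixed $h\ll\epsilon$, its integral over the new contour is exponentially small. The function $u$ is bounded on that contour, which proves the claim.

*Step 3: the commutator estimate.* For $L=L_a^\delta$, integration by parts gives
$$
\|LU\|^2-\|\bar LU\|^2=\operatorname{Re}\langle[L,\bar L]U,U\rangle+O\big(\|U\|(\|LU\|+\|\bar LU\|+\|U\|)\big). \tag{16}
$$
Expand the commutators in the frame $T,L_a^\delta,\bar L_a^\delta$ and sum over $a$. Using $\|TU\|\le2k\|U\|$ and (15), we get
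$$\sum_a\|\bar L^\delta_aU\|^2\le CkZ.$$
The frame property then gives $\|\nabla_{\mathcal D}U\|^2\le Ck^2\|U\|^2+CkZ$. Since $Z=\|U\|^2+k^{-2}\|\nabla_{\mathcal D}U\|^2$, it follows that $\|U\|^2\ge cZ$.

By (14), $\|(-iT-\bar j)U\|^2\le kZ/\epsilon$. Apply (16) with $a=0$, and use (12) and Step 2:
$$
\|L_0^\delta U\|^2\ \ge\ \bar j\int\sinh(2\sigma+2\delta)\,\ell^\delta|U|^2-C\sqrt{k/\epsilon}\,Z\ \ge\ (c-o(1))kZ .
$$
If $\epsilon$ was chosen small enough, this contradicts (15). ∎

### 4.3. A family of barriers

Write $b=(y,b')$, where $b'$ collects the remaining coordinates. We shall fix constants in this order: $\kappa$ large, then $K_1$ large, then $c_0\in(0,1)$ small. Put
$$\phi=c_0+y+K_1y^2-|b'|^2,\qquad\mathcal K=\{b\in\mathcal N:\ y\le0,\ \phi\ge0\}.$$
After fixing $K_1$, we shrink $\mathcal N$ so that $K_1|y|\le\frac12$ and $d\phi$ is close to $dy$. For small $c_0$, the set $\mathcal K$ is then compact, and $\phi\le c_0$ on it.

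Let $\Sigma$ solve $\Sigma'=-\Sigma^2e^{-\kappa\Sigma}$ with $\Sigma(0)=1$. Then
$$1+e^{-\kappa}r\le1/\Sigma(r)\le1+r\qquad(r\ge0). \tag{17}$$
For $\Lambda\ge1$ define
$$\sigma=\sigma_\Lambda=\Sigma(\Lambda\phi),\qquad q=\Lambda\sigma^2e^{-\kappa\sigma},\qquad G=q\coth\sigma .$$
Thus $d\sigma=-q\,d\phi$. On $\mathcal K$, (17) gives
$$G\ge e^{-\kappa}/2,\qquad q\le G,\qquad q\phi\le e^\kappa\sigma. \tag{18}$$

**Lemma 7.** *The constants can be chosen so that, for all $\Lambda\ge1$, $b\in\mathcal K$ and $|\sin\theta|\ge\frac12$, the coefficients in (12) satisfy $\ell\ge G$ and $|\mu_a|\le CG$. Here $C$ is independent of $\Lambda$.*

*Proof.* In this proof, the constants in $O(\cdot)$ may depend on $\kappa$, but not on $K_1$ or $\Lambda$. Put
$$H=\cos\theta\,H_1+\sin\theta\,H_2,\qquad H_\perp=-\sin\theta\,H_1+\cos\theta\,H_2.$$
Then $L_0=\cosh\sigma\,Z_1+i\sinh\sigma\,Z_2$, where
$$
\begin{aligned}
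Z_1&=H+\lambda_1T,&\lambda_1&=F_1+\tanh\sigma\;H_\perp\sigma,\\
Z_2&=H_\perp+\lambda_2T,&\lambda_2&=F_2-\coth\sigma\;H\sigma .
\end{aligned}
$$
The functions $F_1=\operatorname{Re}F/\cosh\sigma$ and $F_2=\operatorname{Im}F/\sinh\sigma$ are smooth in $(b,\theta,\sigma)$ up to $\sigma=0$. Hence $\lambda_1,\lambda_2=O(G)$.

From $[T,H]=H_\perp$ and $[T,H_\perp]=-H$ we obtain
$$
[Z_1,Z_2]=[H_1,H_2]-\lambda_1Z_1-\lambda_2Z_2+(Z_1\lambda_2-Z_2\lambda_1+\lambda_1^2+\lambda_2^2)T .
$$
Also,
$$
[L_0,\bar L_0]=-i\sinh(2\sigma)[Z_1,Z_2]-2i\cosh^2\!\sigma\,(H\sigma)Z_2+2i\sinh^2\!\sigma\,(H_\perp\sigma)Z_1 .
$$
By (9), $[H_1,H_2]$ equals $O(G)T$ plus a combination, with bounded coefficients, of the fields $\operatorname{Re}L_a/\cosh\sigma$ and $\operatorname{Im}L_a/\sinh\sigma$ for $a\ge3$. These formulas give $\mu_a=O(G)$ and
$$\ell=Z_1\lambda_2-Z_2\lambda_1+\lambda_1^2+\lambda_2^2+O(G).$$
Every term here that contains $F_1$ or $F_2$ is $O(G)$. The remaining terms give
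$$
\ell=-\coth\sigma\;H^2\sigma-\tanh\sigma\;H_\perp^2\sigma+\frac{2(H\sigma)^2}{\sinh^2\sigma}-\frac{2(H_\perp\sigma)^2}{\cosh^2\sigma}+O(G).
$$
Now $H^2\sigma=-qH^2\phi+q^2(2/\sigma-\kappa)(H\phi)^2$, and likewise for $H_\perp$. Hence
$$\ell/G=H^2\phi+\tanh^2\!\sigma\;H_\perp^2\phi+qS+O(1),$$
where
$$
S=\Big(\kappa-\frac2\sigma+\frac4{\sinh2\sigma}\Big)(H\phi)^2+\Big(\kappa-\frac2\sigma-\frac4{\sinh2\sigma}\Big)\tanh^2\!\sigma\,(H_\perp\phi)^2 .
$$

Since $Hy=\sin\theta$ and $H_\perp y=\cos\theta$, we have $|H\phi|\ge\frac14$ and $|H_\perp\phi|\le2$. Both $2/\sigma-4/\sinh2\sigma$ and $\tanh^2\sigma/\sigma$ are bounded on $(0,1]$. So $S\ge0$ when $\kappa$ is a large absolute constant.

Finally, $H^2\phi\ge K_1/2-C$ and $H_\perp^2\phi\ge-C$. Taking $K_1$ large gives $\ell/G\ge1$. ∎

It follows that
$$\Psi<\sigma_\Lambda\quad\text{on }\mathcal K\text{ for every }\Lambda\ge1. \tag{19}$$
Indeed, $\min_{\mathcal K}(\sigma_\Lambda-\Psi)$ is attained and is continuous in $\Lambda$. It is positive at $\Lambda=1$, because $\sigma_1>\frac12$ by (17).

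Suppose that the minimum vanishes for some $\Lambda$, at a point $b_1$. Then $\phi(b_1)>0$, since $\sigma_\Lambda=1$ where $\phi=0$. As $\Psi=0$ for $y>0$, we have $\Psi\le\sigma_\Lambda$ on a full neighbourhood of $b_1$. Lemmas 6 and 7 give a contradiction, which proves (19).

### 4.4. Growth near the real circle

**Lemma 8.** *There are $C$ and $R$ such that $|c_j(b)|\le C(1+|j|)^R$ on a neighbourhood of $b=0$.*

*Proof.* Put $W(b,\theta,\Lambda)=\big(u(b,\theta+i\sigma_\Lambda(b)),1\big)$. By (10), we have $L_0W=\mathbf BW$ for a matrix $\mathbf B$, and $L_aW=0$ for $a\ge3$. Uniformly in $\Lambda$,
$$|\mathbf B|\le C,\qquad|\bar L_0\mathbf B|\le CG.$$

Consider a maximum point of $\Lambda^{-R}|W|$ on $\mathcal K\times S^1\times[1,\Lambda_1]$. If $\Lambda=1$, or $\phi=0$, or $|\sin\theta|\le\frac12$, then (8) bounds the maximum independently of $\Lambda_1$. The same is true if $y=0$, since $u=0$ there. We show that for large $R$ no other case occurs.

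At any other maximum point, put $\nu=\operatorname{Re}\langle-iTW,W\rangle/|W|^2$. Since $\Lambda\partial_\Lambda\sigma=-q\phi$, holomorphy in $s$ gives
$$R\le\Lambda\partial_\Lambda\log|W|=q\phi\,\nu.$$
In particular $\nu>0$, and (18) gives
$$R\le e^\kappa\sigma\nu. \tag{20}$$

The point is an interior maximum in $(b,\theta)$. The first derivative test gives
$$|\langle\bar L_aW,W\rangle|=|\langle L_aW,W\rangle|\le C|W|^2.$$
With $L=L_0$, the second derivative test gives
$$
0\ge\operatorname{Re}\bar LL|W|^2=|LW|^2+|\bar LW|^2+2\operatorname{Re}\langle\bar L(\mathbf BW),W\rangle+\operatorname{Re}\langle[L,\bar L]W,W\rangle .
$$
Absorbing the term $\mathbf B\bar LW$, we obtain $\operatorname{Re}\langle[L,\bar L]W,W\rangle\le CG|W|^2$. By (12) and Lemma 7, $\sinh(2\sigma)\,\ell\,\nu\le CG$. Hence $\sigma\nu\le C$, which contradicts (20) for large $R$.

Thus $|W|\le C\Lambda^R$ for all $\Lambda\ge1$. Let $b\in\mathcal K$ with $\phi(b)>c_0/2$. By (17), every $\sigma\in(0,\frac12]$ equals $\sigma_\Lambda(b)$ for some $1\le\Lambda\le C/\sigma$. Therefore
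$$|u(b,\theta+i\sigma)|\le C\sigma^{-R}.$$
For $y\ge0$ this bound is trivial. Taking Fourier coefficients at $\sigma=1/j$ proves the lemma. ∎

### 4.5. End of the proof of Theorem 4

By Lemma 8, $u^+=\sum_jc_j(b)e^{ij\theta}$ is a distribution near $\{0\}\times S^1$. It has three properties:

- it solves $(X_0+B_0)u^+=f$ for real $s=\theta$;
- it vanishes for $y>0$;
- it equals $u$ where $|\sin\theta|<1/\sqrt2$.

Apply the same argument to the complex conjugate system, and conjugate back. This gives a distribution $u^-$ with the same three properties. Its $l$-th component has frequencies in $d_l-2\mathbb N_0$.

The difference $u^+-u^-$ solves a homogeneous linear transport equation. Its support is therefore invariant under the real vector field $X_0$. This support lies in $\{y\le0,\ \sin\theta\ne0\}$, and $X_0y=\sin\theta$. So it does not meet $\{0\}\times S^1$.

Hence $u^+=u^-$ for $b$ near $0$. By (11), the $l$-th component has only frequencies $j$ with $|j|\le d_l$ and $j\equiv d_l \pmod 2$.

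If $d_l<0$, this gives $u^l=0$. Otherwise, near $v_0$, the restriction of $u^l(x,\cdot)$ to each plane close to $\operatorname{span}(\partial_1,\partial_2)$ is a homogeneous polynomial of degree $d_l$. Thus
$$(w\cdot\partial_v)^{d_l+1}u^l(x,v)=0$$
for $(x,v,w)$ near $(0,\partial_1,\partial_2)$. This expression is polynomial in $w$, so it vanishes for all $w$. Therefore $u$ is polynomial near $z(0)$. ∎

## 5. Proofs of Theorems 1 and 2

The condition $I_{\mathcal A}f(\gamma)=0$ says that $(X+\mathcal A)u=f$ has a solution along $\gamma$ that vanishes at both ends. In both theorems it is assumed for both orientations. We may therefore pass to the system (1), written $Pu=f$.

It suffices to find a polynomial solution that vanishes over $\partial M$. Adding its two components on $SM$ then gives the required $p$.

### 5.1. Reduction at the boundary

The following standard reduction is a version of [SU, Lemma 4].

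**Lemma 9.** *There is a polynomial section $p_0$, vanishing over $\partial M$, such that $f-Pp_0$ vanishes to infinite order at $\partial M$. In the setting of Theorem 2, this holds near $x_0$.*

*Proof.* Let $r$ be the distance to $\partial M$. Suppose that $f=r^jh$ with $h$ polynomial.

Let $v$ be a unit direction of strict convexity at $x\in\partial M$, taken close to $(x_0,v_0)$ in the local case. The chords with initial velocity $v+\epsilon\partial_r$ shrink to $x$ as $\epsilon\downarrow0$. The integral of $f$ over each chord, weighted by the integrating factor of $P$, vanishes. Dividing by $\int r^j\,dt$ and letting $\epsilon\to0$ gives $h(x,v)=0$.

Since $h$ is polynomial, it vanishes on all of $T_x\partial M$. In a collar we can therefore write $h=(Xr)h_0+rh_1$ with $h_0,h_1$ polynomial. Then
$$f-P\big(r^{j+1}h_0/(j+1)\big)$$
is divisible by $r^{j+1}$, and its weighted integrals still vanish. Induction on $j$ and Borel's lemma give $p_0$. ∎

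Replace $(u,f)$ by $(u-p_0,f-Pp_0)$. Extend $g$ and $\mathcal A$ smoothly across $\partial M$, and extend $u$ and $f$ by zero. Then $f$ is smooth.

The section $u$ solves $Pu=f$ along every geodesic under consideration, and each such geodesic reaches the exterior, where $u=0$. Smooth dependence for ODEs shows that $u$ is smooth.

*Proof of Theorem 2.* Let $\rho$ be the signed distance to $\partial M$, positive outside $M$. By Theorem 4, $u$ agrees near $(x_0,v_0)$ with a polynomial section that vanishes for $\rho\ge0$. For this section, $Pu=f$ is a polynomial identity in $v$, so it holds in every direction. Adding back $p_0$ finishes the proof. ∎

### 5.2. Good points

For Theorem 1, add a thin open collar to obtain a manifold $M_1\supset M$. We choose it so that geodesics leaving $M$ exit $M_1$ without returning. In case (a) we may also assume that $M_1$ has no conjugate points.

Call a point of $SM_1$ *good* if $u$ is polynomial near it, and *bad* otherwise. The bad set is a compact subset of $SM$. We must show that it is empty.

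Given a smooth local unit vector field $\mathsf v(x)$, define a polynomial section by
$$
p^l(x,w)=\frac1{d_l!}(w\cdot\partial_v)^{d_l}u^l(x,\mathsf v(x)), \tag{21}
$$
with $p^l=0$ if $d_l<0$. We shall use the following observation.

$(*)$ Let $O$ be an open set of good points. Suppose that each nonempty fibre $O_x$ is connected and contains $\mathsf v(x)$. Then $u=p$ on $O$, and $Pp=f$ over the projection of $O$.

Indeed, the polynomial that represents $u$ is locally constant along $O_x$. At $\mathsf v(x)$ it is given by (21).

### 5.3. Simple manifolds

The oriented geodesics of $M_1$ form a connected manifold $\mathcal G$, and $SM_1\to\mathcal G$ is a submersion. Let $\mathcal W\subset\mathcal G$ consist of the geodesics whose lifts contain no bad point. This set is open. It is nonempty, since some geodesics miss $M$.

Suppose that $\mathcal W\ne\mathcal G$. Then some open coordinate ball in $\mathcal W$ has a boundary point $\gamma\notin\mathcal W$. So there is a smooth function $\beta$ near $\gamma$ with
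$$\beta(\gamma)=0,\qquad d\beta(\gamma)\ne0,\qquad\{\beta>0\}\subset\mathcal W.$$
Regard $\beta$ as a flow-invariant function near the lift $z(t)$ of $\gamma$.

The tangent space $T_\gamma\mathcal G$ consists of the normal Jacobi fields $J_1$ along $\gamma$. By nondegeneracy of the symplectic form,
$$d\beta(J_1)=\langle J,\dot J_1\rangle-\langle\dot J,J_1\rangle$$
for some nonzero normal Jacobi field $J$. The vertical and horizontal gradients of $\beta$ at $z(t)$ are thus $J(t)$ and $-\dot J(t)$. Since there are no conjugate points, $J$ has at most one zero.

*Points where $J\ne0$ are good.* Suppose that $J(t_1)\ne0$. Then $\beta$ can be used as a fibre coordinate near $z(t_1)$. Apply $(*)$ to the half $\{\beta>0\}$ of a coordinate box. We get a polynomial section $p$ with $Pp=f$ near $\gamma(t_1)$, and with $u=p$ on this half-box.

If a point $z(t)$ in the box is good, then $u=p$ near $z(t)$, because the two polynomials agree on an open part of each nearby fibre. ODE uniqueness for $P(u-p)=0$ then gives $u=p$ near $z(t_1)$.

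So the set of good times is open and closed in $\{J\ne0\}$. Each component of $\{J\ne0\}$ contains times at which $\gamma$ is outside $M$. Hence every time with $J\ne0$ is good.

*The remaining point is good.* Suppose that $J(t_0)=0$, and write $z(t_0)=(x_0,v_0)$. The map $S_{x_0}M_1\to\mathcal G$ is an immersion. Subtract from $\beta$ a large multiple of the squared coordinate distance to $\gamma$. This preserves the properties of $\beta$ listed above, and makes $v_0$ a nondegenerate local maximum of $\beta(x_0,\cdot)$.

For $x$ near $x_0$, the function $\beta(x,\cdot)$ is now strictly concave on a small ball in fibre coordinates. It attains its maximum $\rho(x)$ at a point $\mathsf v(x)$ that depends smoothly on $x$. We have
$$\rho(x_0)=0,\qquad\nabla\rho(x_0)=-\dot J(t_0)\ne0.$$
At $z(t)$, the function $\beta$ vanishes and has vertical gradient $J(t)$. Therefore
$$\rho(\gamma(t))\ge c|J(t)|^2\ge c'(t-t_0)^2 .$$
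So $\rho$ satisfies the geometric hypotheses of Theorem 4.

Define $p$ by (21). It is smooth on a full neighbourhood of $x_0$. The fibres of $\{\beta>0\}$ in our coordinate ball are convex. By $(*)$, $u=p$ on this set, and $f-Pp=0$ over $\{\rho>0\}$.

For small $t-t_0\ne0$, the point $z(t)$ is good and $J(t)\ne0$. As above, it follows that $u=p$ near $z(t)$. Theorem 4 now applies to $u-p$, and shows that $z(t_0)$ is good.

Thus $\gamma\in\mathcal W$, a contradiction. This proves case (a).

### 5.4. Convex functions and surfaces

In case (b), $M$ is non-trapping. Extend the strictly convex function slightly beyond $M$. Suppose that the bad set is nonempty, and let $x_0$ maximize the function on the projection of the bad set. Subtract its value at $x_0$ and call the result $\rho$.

All points over $\{\rho>0\}$ are good. By $(*)$, there is a polynomial section $p$ near $x_0$ with $u=p$ over $\{\rho>0\}$.

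If $d\rho(x_0)=0$, this set contains a punctured neighbourhood of $x_0$. Then $u=p$ near $x_0$ by continuity.

If $d\rho(x_0)\ne0$, apply Theorem 4 to $u-p$. It shows that every unit vector in $\ker d\rho(x_0)$ is good. Any one of these vectors provides a polynomial section $p_1$ near $x_0$, with $Pp_1=f$ and with $p_1=u$ over $\{\rho>0\}$. ODE uniqueness gives $u=p_1$ near every vector at $x_0$ transverse to $\{\rho=0\}$.

In either case all of $S_{x_0}M_1$ is good, a contradiction. This proves case (b).

Finally, a compact non-trapping surface with strictly convex boundary admits a smooth strictly convex function. This is a theorem of Betelú–Gulliver–Littman [BGL]; see [PSUZ, Lemma 2.2]. So (c) follows from (b). ∎

## 6. Proof of Corollary 3

**(i)** We use the pseudo-linearization of [PSU1, PSUZ]. Let $U,U'$ solve
$$XU+\mathcal AU=0,\qquad XU'+\mathcal A'U'=0,$$
with value $\mathrm{Id}$ on incoming vectors. Then $G=U(U')^{-1}$ equals $\mathrm{Id}$ over $\partial M$. The function $W=G-\mathrm{Id}$ satisfies
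$$XW+\mathcal AW-W\mathcal A'=\mathcal A'-\mathcal A .$$
This is an attenuated transport equation on $\mathbb C^{N\times N}$ with $m=1$. By Theorem 1 and ODE uniqueness, $G$ is a smooth function of $x$ alone. The odd and even parts of $XG+\mathcal AG=G\mathcal A'$ are the stated relations.

**(ii)** Let $a$ be a scalar attenuation. Following [A], write $d_a=X+a$ on pairs consisting of a one-form and a function. Its values are pairs consisting of a 2-tensor and a one-form. Theorem 1.2 of [A] states that if $I_a$ is s-injective, then
$$C^{-1}\|\mathcal S_af\|_{L^2(M)}\le\|N_af\|_{H^1(\widetilde M)}\le C\|\mathcal S_af\|_{L^2(M)}.$$
Here $\widetilde M$ is a slightly larger simple manifold, $N_a=I_a^*I_a$ on $\widetilde M$, and $\mathcal S_a$ is the solenoidal projection. So we need only extend Theorem 1(a) to pairs $f\in L^2$.

Let $I_af=0$, and extend $f$ by zero to $\widetilde M$. By [A, Proposition 2.1],
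$$f=f^s+d_ap,\qquad p\in H^1_0(\widetilde M),\qquad d_a^*f^s=0.$$
Then $I_af^s=0$. The normal operator is elliptic on solenoidal pairs [A, Proposition 3.1], so $f^s$ is smooth in the interior of $\widetilde M$. Near $\partial\widetilde M$ we have $f^s=-d_ap$ and $d_a^*d_ap=0$. Elliptic boundary regularity shows that $f^s$ is smooth there too.

By Theorem 1 on $\widetilde M$, $f^s$ is potential. It is also solenoidal, so it vanishes. Thus $d_ap=0$ outside $M$. Integrating along the geodesics that exit without meeting $M$ gives $p=0$ outside $M$. Hence $f=d_ap$ with $p\in H_0^1(M)$, as required.

**(iii)** Taking $a=0$ in (ii), every smooth simple metric is s-injective on $L^2$ symmetric 2-tensors. Stefanov and Uhlmann proved the stated local rigidity near every simple metric with this property [SU, Theorem 3]. ∎
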